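\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An index theorem for compact cycles in coverings of projective
varieties and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using $L^2$ Hodge theory, we determine the sign of the intersection form on
the compact cycles of maximal dimension in an arbitrary, not necessarily
Galois, covering of a smooth projective variety. As applications we obtain a
weak Lefschetz theorem in higher codimension under a purely numerical
hypothesis, and we extend Arakelov's positivity theorem from families of
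curves to families of aspherical varieties.
\end{abstract}

\section{Introduction}

By a theorem of Mumford and Grauert \cite{Mu}, \cite{Gra}, curves on a surface
which can be contracted to a point have a negative definite intersection
matrix. De Cataldo and Migliorini \cite{dCM} found the corresponding statement
in higher dimension:

\begin{theo}[de Cataldo--Migliorini]
Let $M\to M'$ be a semismall morphism of projective varieties, where $M$ is
smooth of dimension $2n$. Then $(-1)^n$ times the intersection matrix of the
$n$-dimensional components of a fiber is positive definite.
\end{theo}

On a surface one can trade the contraction for a hypothesis on the fundamental
group. Compact curves in an infinite connected covering of a projective surface
have a negative semidefinite intersection matrix. This is a form of Nori's weak
Lefschetz theorem \cite{N}. Napier and Ramachandran \cite{NR} extended Nori's
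theorem to higher codimension, under hypotheses such as ampleness of the normal
bundle. Dingoyan \cite{Di} studied compact divisors in complete K\"ahler
manifolds of infinite volume by $L^2$ Hodge theory.

The problem we consider is whether the sign in Theorem 1.1 survives in the
same way for cycles of higher codimension. One cannot reduce it to a statement
about contractions. Coverings of projective varieties need not be
holomorphically convex, and according to \cite{O1}, \cite{O2} this happens even
for universal coverings.

A {\it compact $r$-cycle} in a complex manifold is a finite real linear
combination $Z$ of compact irreducible analytic subsets of dimension $r$. We
write $|Z|$ for its support. Our main theorem is the following:

\begin{theo}
Let $M$ be a smooth complex projective variety of dimension $r+c$, where
$1\le c\le r$, and let $Y\to M$ be any unramified covering. Let $Z$ be a
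compact $r$-cycle in $Y$. Then at least one of the following holds:
\begin{itemize}
\item[{\bf A.}] $|Z|$ meets a compact irreducible analytic subset of $Y$ of
dimension greater than $r$;
\item[{\bf B.}] for all ample classes $A_1,\ldots,A_{r-c}$ on $M$,
\[(-1)^c\,Z\cdot Z\cdot A_1\cdots A_{r-c}\ \ge\ 0 .\]
\end{itemize}
In particular, if $\dim Y=2n$ and $Y$ has no compact analytic subset of
dimension greater than $n$, then $(-1)^n$ times the intersection form on
compact $n$-cycles is positive semidefinite.
\end{theo}

Nothing is assumed about $\pi_1(M)$, about the singularities of $Z$, or about
its normal cone. The covering need not be Galois, so von Neumann dimensions are
not available. The coverings in our applications are in general not Galois.

The first application is a theorem of Nori's type in which positivity of the
normal bundle is replaced by the sign of one intersection number.

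\bigskip

\noindent{\bf Theorem 5.1} {\it Let $M$ be as above and let $Z$ be an $r$-cycle
in $M$ with connected support. Let $\Lambda$ be the image of $\pi_1(|Z|)$ in
$\pi_1(M)$. Suppose that $(-1)^cZ\cdot Z\cdot A^{r-c}<0$ for some ample $A$.
Then there is an irreducible subvariety $V\subset M$ such that:
\begin{enumerate}
\item[1)] $\dim V>r$ and $V$ meets $|Z|$;
\item[2)] the image of $\pi_1(V^{\rm norm})$ in $\pi_1(M)$ has a subgroup of
finite index which is conjugate into $\Lambda$.
\end{enumerate}}

The second application concerns families. Recall that a variety has {\it large
fundamental group} if its universal covering contains no compact analytic
subset of positive dimension \cite{K}. Aspherical projective manifolds have
this property.

\bigskip

\noindent{\bf Theorem 6.1} {\it Let $f:X\to B$ be a smooth morphism of smooth
projective varieties. Suppose that its fibers are connected of dimension
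$m\ge1$ and have large fundamental group. Put $e=c_m(\Omega^1_{X/B})$. Then for
every projective variety $V$ of dimension $jm$ and all morphisms
$g_1,\ldots,g_j:V\to X$,
\[\int_V g_1^*e\cdots g_j^*e\ \ge\ 0 .\]}

For $m=1$ this is Arakelov's theorem that the relative canonical bundle of a
smooth family of curves of positive genus is nef \cite{A}. For every $m$ it
gives the nonnegativity of all monomials in the classes $f_*(e^{j+1})$.

\begin{rem}{\rm When $B$ is a point and $V=X$, the inequality reads
$(-1)^m\chi_{\rm top}(X)\ge0$. This is the sign predicted by the
Chern--Hopf--Thurston conjecture and by Arapura and Wang \cite{AW}. Deng and
Wang \cite{DW} obtained it in the presence of a large linear representation.
Our concern here is with arbitrary cycles and with families. We do not know a
place where Theorem 1.2 was stated as a conjecture in this generality.}
\end{rem}

The idea of the proof is as follows. A fixed line bundle on $Y$ has sections
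which vanish to an arbitrarily high order $t$ along $Z$ and have a compact base
locus. So $Z$ becomes contractible after a twist of size $1/t$. For the zero
section of a vector bundle, twisting is the device of Bloch and Gieseker
\cite{BG}, used further in \cite{FL} and \cite{DPS}. In our nonlinear situation
the contraction can be badly singular, and it changes with $t$. We therefore
work with complete K\"ahler metrics on an open subset of $Y\times\PP^n$, and use
a convexity argument to select a metric for which the Hodge--Riemann relations
nearly apply.

Section 2 contains the convexity argument. In section 3 we collect the facts we
need about sections and forms near a compact cycle. The main theorem is proved
in section 4, and the applications in sections 5 and 6.

\section{A convexity theorem}

Let $(W,\eta)$ be a complete K\"ahler manifold of dimension $d$. Denote by $H^k$
its reduced $L^2$ cohomology: the closed $L^2$ forms of degree $k$ modulo the
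closure of $dC_c^\infty$. We use the following standard facts (see \cite{Gro}).

\begin{itemize}
\item Every class has a unique harmonic representative. Its norm $\|\cdot\|$ is
at most the norm of any other representative. If $\nu$ and $d\nu$ are in $L^2$,
then $d\nu$ represents zero.
\item The spaces $H^k$, the pairing $\langle a,b\rangle=\int a\wedge b$, and
multiplication by bounded closed forms depend only on the quasi-isometry class
of $\eta$.
\item Harmonic projection commutes with the decomposition into types and with
the Lefschetz decomposition. So $\eta^j:H^{d-j}\to H^{d+j}$ is invertible, and
both it and its inverse have norm bounded in terms of $d$.
\item If $a$ is a real primitive class of type $(p,p)$ and $2p\le d$, then
\begin{equation}\label{HR}
(-1)^p\langle\eta^{d-2p}a,a\rangle=(d-2p)!\,\|a\|^2 .
\end{equation}
\end{itemize}

The next theorem is modeled on Schmid's theorem of the fixed part \cite{S}, with
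the K\"ahler cone in place of the base of a variation of Hodge structure.

\begin{theo}
Let $T\ge9$, $C\ge1$ and $0<\eps\le1$. Let $\eta_x=\eta_0+x\lambda$, for
$1\le x\le T$, be complete K\"ahler forms on a manifold $W$ of dimension $3n$,
with $-C\eta_x\le x\lambda\le C\eta_x$. Let $\tau\in H^{2n}$ and
$\beta\in H^{4n}$ be real classes. Suppose that for every $x$, in the norm
defined by $\eta_x$:
\begin{enumerate}
\item[1)] $\|\beta\|\le C$, and $\beta$ is within $\eps$ of a class of type
$(2n,2n)$;
\item[2)] $\|x\lambda\beta\|\le\eps$ and $\|\eta_x\beta\|\le\eps$;
\item[3)] there is $\gamma_x\in H^{4n-2}$ with $\|\gamma_x\|\le C$ and
$\|\eta_x^n\tau-\beta-x\lambda\gamma_x\|\le\eps$.
\end{enumerate}
Then, with $C'$ depending only on $n$ and $C$,
\[(-1)^n\langle\tau,\beta\rangle\ \ge\ -C'\Big(\frac1{\log T}+\eps\Big)^{1/2}.\]
\end{theo}
{\bf Proof.} The metrics $\eta_x$ are mutually quasi-isometric, so the spaces
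$H^k$ do not depend on $x$. All constants below depend only on $n$ and $C$. Put
\[a_x=(\eta_x^n)^{-1}\beta\in H^{2n},\qquad
f(x)=(-1)^n\langle a_x,\beta\rangle .\]
The function $f$ is smooth, and $|f|\le C_1$.

Fix $x$ and write $\eta=\eta_x$, $a=a_x$, $\ell=x\lambda$. Define
\[b=(\eta^n)^{-1}(\ell\eta^{n-1}a)\in H^{2n},\qquad
p=\ell a-\eta b\in H^{2n+2}.\]
Then $\eta^{n-1}p=0$. Thus $p$ is primitive if $n\ge2$, and $p=0$ if $n=1$. In
the latter case the terms below containing $\eta^{n-2}$ are absent.

Differentiating $\eta_x^na_x=\beta$ gives $xa_x'=-nb$. It follows that
$f'=-n(-1)^n\langle\lambda\eta^{n-1}a,a\rangle$, and then that
\begin{align*}
x^2f''&=(-1)^n\big(2n^2\langle\eta^nb,b\rangle
-n(n-1)\langle\eta^{n-2}\ell a,\ell a\rangle\big)\\
&=n(n+1)(-1)^n\langle\eta^nb,b\rangle
+n(n-1)(-1)^{n+1}\langle\eta^{n-2}p,p\rangle .
\end{align*}

The classes $a,b,p$ have bounded norms. By 1) they are within $O(\eps)$ of the
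types $(n,n)$, $(n,n)$ and $(n+1,n+1)$ respectively. We have
$\eta^{n+1}a=\eta\beta$ and $\eta^{n+1}b=\ell\beta$. So by 2) the classes $a$
and $b$ are within $O(\eps)$ of their primitive parts. Now (\ref{HR}) gives
\begin{equation}\label{conv}
f(x)\ge-C_2\eps,\qquad \|\ell a\|^2\le C_2\big(x^2f''(x)+C_2\eps\big).
\end{equation}

We claim that $x^2f''(x)\le m:=9C_1/\log T$ for some $x$. Otherwise $f+m\log x$
is convex. Write $\sqrt T=(1-q)+qT$, where $q=1/(\sqrt T+1)\le1/4$. Convexity
gives
\[-C_1+\tfrac12m\log T\le C_1+\tfrac14m\log T,\]
which contradicts the definition of $m$.

For such an $x$, condition 3) gives
\[\langle\tau,\beta\rangle=\langle\eta^n\tau,a\rangle
=\langle\beta,a\rangle+\langle\gamma_x,\ell a\rangle+O(\eps).\]
The theorem now follows from (\ref{conv}). \hfill$\Box$

\section{Sections and forms near a compact cycle -- basic facts}

We write $I_Z$ for the ideal sheaf of $|Z|$. We normalize $d^c$ so that the
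curvature of a Hermitian line bundle with local holomorphic frame
$\mathfrak e$ is $-dd^c\log|\mathfrak e|^2$.

\subsection{Sections of a fixed line bundle}

The use of $L^2$ sections on a covering, together with a count of the conditions
imposed along a compact subvariety, is taken from Napier and Ramachandran
\cite{NR}.

\begin{lemma}
Let $Y\to M$ be a covering of a smooth projective variety. There is a very ample
line bundle $L$ on $M$ with the following property. For every compact cycle $Z$
in $Y$ and every $t\ge1$ there exist:
\begin{enumerate}
\item[1)] a compact analytic subset $B_t\subset Y$ and a neighborhood $U_t$ of
$|Z|$;
\item[2)] finitely many sections in $H^0(Y,L\otimes I_Z^t)$ which have no common
zero on $U_t\setminus B_t$ and define an immersion of this set into a projective
space.
\end{enumerate}
\end{lemma}
{\bf Proof.} Let $A$ be very ample on $M$, and put $L_0=K_M\otimes A^k$ with $k$
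large. Pull back metrics from $M$. Let $\mathcal H$ be the Hilbert space of $L^2$
holomorphic sections of $L_0$ on $Y$.

The manifold $Y$ is complete, and each of its points is the center of a
coordinate ball of fixed size. The $L^2$ estimate for $\bar\partial$ with a
logarithmic weight \cite{D1} therefore gives, for each $y\in Y$, a section
$\sigma\in\mathcal H$ with $|\sigma(y)|=1$ and with norm bounded independently of
$y$. So the evaluation functionals ${\rm ev}_y$ have norms bounded away from
zero. By the mean value inequality they tend weakly to zero as $y\to\infty$.

The sheaf $L_0\otimes\cO/I_Z^t$ is coherent with compact support. Hence the
subspace $\mathcal H_t\subset\mathcal H$ of sections of $L_0\otimes I_Z^t$ has
finite codimension. Let $B_t$ be its base locus. For $y\in B_t$ the functional
${\rm ev}_y$ lies in the annihilator of $\mathcal H_t$. This space has finite
dimension, so weak and strong convergence agree on it. Therefore $B_t$ contains
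no sequence tending to infinity, and it is compact.

Finitely many elements of $\mathcal H_t$ cut out $B_t$ near $|Z|$. Multiply them
by a basis of $H^0(M,A)$, and take $L=L_0\otimes A$. \hfill$\Box$

\subsection{Deformation to the normal cone}

Let $(Y,\omega)$ be a K\"ahler manifold of dimension $2n$, let $Z$ be a compact
$n$-cycle, and let $K$ be a compact neighborhood of $|Z|$.

\begin{lemma}
The class of $Z$ in $H_c^{2n}({\rm int}\,K,\R)$ contains a smooth real closed
form $\delta$ of type $(n,n)$.
\end{lemma}
{\bf Proof.} Bott--Chern cohomology can be computed with forms or with currents
\cite{Sch}. So the current of integration $[Z]$ equals a smooth $(n,n)$-form
plus $dd^cg_0$. Off $|Z|$ the current $dd^cg_0$ is smooth. By
\cite[Theorem 1.2.2]{GS} we can write there
$g_0=g_1+\partial g_2+\bar\partial g_3$ with $g_1$ smooth. Let $\rho$ vanish near
$|Z|$ and equal $1$ outside a compact subset of ${\rm int}\,K$. Then
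\[g=g_0-\rho g_1-\partial(\rho g_2)-\bar\partial(\rho g_3)\]
has compact support in ${\rm int}\,K$, and $[Z]-dd^cg$ is smooth. Take its real
part. \hfill$\Box$

\medskip

Let $\C^*$ act on $Y\times\C$ through the second coordinate $w$. The ideal
$I_Z+(w)$ is invariant and has compact cosupport. Functorial principalization
\cite{BM}, \cite{W} gives a morphism
\[\pi:\cY\longrightarrow Y\times\C\]
which makes this ideal invertible. It is a finite composition of blow ups with
smooth invariant centers lying over $|Z|\times\{0\}$. This is a resolved form of
the deformation to the normal cone \cite{F}.

Let $\cY^\circ\subset\cY$ be the invariant open set on which $w$ generates the
ideal. It contains $Y\times\C^*$. It also contains the strict transform
$\widetilde Z$ of $Z\times\C$. Indeed, if an element of $I_Z$ generated the ideal
at a point of $\widetilde Z$, then $w$ would vanish identically on $\widetilde Z$
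near that point. By the definition of $\cY^\circ$, for any line bundle $L$,
\begin{equation}\label{div}
\sigma\in H^0(Y,L\otimes I_Z^t)\quad\Longrightarrow\quad
\sigma/w^t\ \hbox{ is holomorphic on }\cY^\circ .
\end{equation}
We write $\iota$ for contraction with the generator of the action of
$S^1\subset\C^*$.

\begin{lemma}
There is an $S^1$-invariant smooth function $\psi$ on $Y\times\C^*$ such that:
\begin{enumerate}
\item[1)] $\theta=\omega+dd^c\psi$ extends smoothly to $\cY$, satisfies
$\theta\ge\omega/2$, and is K\"ahler where $|w|<1/3$;
\item[2)] $\psi=c_0\log|w|^2+c_1$ where $|w|\ge1/2$, with constants $c_0,c_1$;
\item[3)] $\mu=\partial\psi/\partial\log|w|^2$ extends to a bounded smooth
function on $\cY$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Apply the usual construction of a K\"ahler metric on a blow up to
$\omega/2+dd^c|w|^2$, and average over $S^1$. This gives an invariant function
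$\psi_0$, with compact support in $\{|w|\le1/4\}$, such that
$\omega/2+dd^c|w|^2+dd^c\psi_0$ extends to a K\"ahler form on $\cY$. Locally on
$\cY$, the function $\psi_0$ is a smooth function plus a combination of terms
$\log|f_i|^2$, where the $f_i$ define invariant divisors. So its derivative along
the $\C^*$-action is smooth.

Add to $\psi_0$ a smooth radial subharmonic function of $w$ which equals $|w|^2$
for $|w|\le1/3$ and is affine in $\log|w|$ for $|w|\ge1/2$. \hfill$\Box$

\begin{lemma}
There are $S^1$-invariant real forms $\tau_k$ of degree $2n-2k$ on $\cY^\circ$,
for $0\le k\le n$, such that:
\begin{enumerate}
\item[1)] $d\tau_0=0$ and $d\tau_{k+1}=-\iota\tau_k$;
\item[2)] their supports lie over $K$ and are proper over $\C$;
\item[3)] where $|w|\ge1/4$ we have $\tau_0=\delta$ and $\tau_k=0$ for $k>0$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Condition 1) says that $\hat\tau=(\tau_k)$ is closed for the
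differential $d_{S^1}$ of the Cartan model of equivariant cohomology \cite{GuS}.
The invariant cycle $\widetilde Z$ has an equivariant class with support in
$|\widetilde Z|$. Represent it by a Cartan form supported in a small invariant
neighborhood of $|\widetilde Z|$. This gives 1) and 2).

Over the annulus $1/8<|w|<1/2$ the action is free. There the equivariant
cohomology of ${\rm int}\,K\times{\rm annulus}$, with supports proper over the
annulus, is $H_c^*({\rm int}\,K)$. The forms $\hat\tau$ and $\delta$ have the same
class in it, so $\hat\tau-\delta=d_{S^1}\hat\nu$. Let $\rho(|w|)$ be $0$ for
$|w|\le1/6$ and $1$ for $|w|\ge1/5$. Replace $\hat\tau$ by
$\hat\tau-d_{S^1}(\rho\hat\nu)$, and continue it by $\delta$ for $|w|\ge1/4$.
\hfill$\Box$

\section{The main theorem and its proof}

Theorem 1.2 will follow from a statement in which coverings no longer appear.

\begin{theo}
Let $Y$ be a complex manifold of dimension $2n$. Let $L$ be a Hermitian line
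bundle on $Y$ whose curvature $\omega$ is a complete K\"ahler form, and let $Z$ be
a compact $n$-cycle. Suppose that:
\begin{enumerate}
\item[a)] $L$ has bounded holomorphic sections $s_0,\ldots,s_n$ with no common
zero on $|Z|$;
\item[b)] for every $t\ge1$ there are a neighborhood $U_t$ of $|Z|$, a closed
analytic subset $B_t\subset U_t$ of dimension at most $n$, and finitely many
sections $\sigma_a\in H^0(Y,L\otimes I_Z^t)$ which define an immersion of
$U_t\setminus B_t$.
\end{enumerate}
Then $(-1)^nZ\cdot Z\ge0$.
\end{theo}

We construct the data of Theorem 2.1 for any given $T$ and $\eps$, with $C$
independent of both. The construction uses an integer $t$, a small number
$\eps_1$ and a large number $R$, which are chosen in this order. A constant
written $C_T$ may depend on $T$, but not on these three parameters.

\subsection{The manifold $W$}

Let $z_0,\ldots,z_n$ be homogeneous coordinates on $\PP^n$, and let $h$ be the
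Fubini--Study curvature form of $\cO(1)$. Consider the section $s=\sum s_iz_i$ of
$L\boxtimes\cO(1)$, scaled so that $v=-\log|s|^2\ge1$. Put
\[D=\{s=0\},\qquad W=(Y\times\PP^n)\setminus D .\]
Then $\dim W=3n$, and on $W$ we have
\begin{equation}\label{v}
dd^cv=\omega+h .
\end{equation}

Let $U\subset Y$ be the set where the $s_i$ do not all vanish. Over $U$ the
manifold $W$ is a bundle of affine spaces $\C^n$. Fix a compact neighborhood
$K\subset U$ of $|Z|$, and fix the objects $\delta,\cY,\psi,\theta,\mu,\tau_k$ of
section 3.2.

Let $\kappa'$ be a Thom form of this affine bundle. It is a closed $2n$-form on
$U\times\PP^n$, with support disjoint from $D$ and with integral $1$ on each
fiber. Write its class as $\sum a_jh^{n-j}$, where $a_j\in H^{2j}(U)$ and
$a_0=1$. By (\ref{v}) the form $(\omega+h)\wedge\kappa'$ is exact on
$U\times\PP^n$. Hence $a_{j+1}=-\omega a_j$. So there is a smooth form $\nu$ on
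$U\times\PP^n$ with
\begin{equation}\label{kappa}
\kappa'=\kappa+d\nu,\qquad\hbox{where}\quad
\kappa=\sum_{j=0}^n(-\omega)^j\wedge h^{n-j}.
\end{equation}
We put
\[\beta=\kappa'\wedge\delta .\]
This is a closed form with compact support in $W$.

\subsection{The twist}

We now pull forms back from $\cY$ by the multivalued map $w=s^{1/t}$. This is the
Chern--Weil construction in the form given by Mathai and Quillen \cite{MQ}. We
write it out.

Let $\mathfrak e$ be a local holomorphic frame of $L\boxtimes\cO(1)$. Write
$s=\zeta\mathfrak e$ and $|\mathfrak e|^2=\exp(-\varphi)$. Let $i\alpha$ be the
Chern connection form in the frame $\mathfrak e/|\mathfrak e|$. For a local
branch of $\zeta^{1/t}$ put
\[\Phi(y,z)=\big(y,\ \zeta^{1/t}\exp(-\varphi/2t)\big)\in Y\times\C^*,\]
so that $|w\circ\Phi|=|s|^{1/t}$. For an $S^1$-invariant form $\rho$ on
$\cY^\circ$ define
\[\rho^\sharp=\Phi^*\rho+t^{-1}\alpha\wedge\Phi^*(\iota\rho).\]
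A change of frame and of branch replaces $\alpha$ by $\alpha-d\gamma$, and
rotates $\Phi$ by $\gamma/t$ plus a constant. So $\rho^\sharp$ is globally
defined on $W$. From $d\iota\rho=-\iota d\rho$ we get
\[d(\rho^\sharp)=(d\rho)^\sharp+t^{-1}d\alpha\wedge(\iota\rho)^\sharp .\]
Here $d\alpha$ is a constant multiple of $\omega+h$. By Lemma 3.4 the form
\[\tau=\sum_k\,(t^{-1}d\alpha)^k\wedge\tau_k^\sharp\]
is closed. Its support lies over $K$, and $\tau=\delta$ where
$|s|^{1/t}\ge1/4$. For large $t$ it follows that $\beta=\kappa'\wedge\tau$ and
\begin{equation}\label{ZZ}
\int_W\tau\wedge\beta=\int_Y\delta\wedge\delta=Z\cdot Z .
\end{equation}

Next put $\lambda=\omega+dd^c\big(\psi(y,|s|^{1/t})\big)$. At a given point we may
choose a {\it normal} frame, one for which $\varphi$ and $d\varphi$ vanish there.
At that point $\alpha=0$, the differential of $\Phi$ is complex linear, and
$\rho^\sharp=\Phi^*\rho$. Since $dd^c\varphi=\omega+h$, the chain rule in such a
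frame gives
\begin{equation}\label{lambda}
\lambda=\theta^\sharp-t^{-1}\mu^\sharp\,(\omega+h),\qquad
\theta^\sharp\ge\omega/2 .
\end{equation}

\subsection{The metrics}

Take the sections $\sigma_a$ of b) for the given $t$. Consider the smooth
plurisubharmonic function
\[F=\sum_a|\sigma_a|^2/|s|^2=\sum_{a,i}|\sigma_az_i/s|^2\]
on $W$. By Lemma 3.4, the map $\Phi$ sends the support of $\tau$ into a compact
subset of $\cY^\circ$. By (\ref{div}), $F$ is therefore bounded on the support of
$\tau$. This is the only place where the order of vanishing is used.

Choose $m>0$ larger than this bound. Let $q$ be a smooth convex function which
vanishes on $(-\infty,m]$ and has positive derivative on $(m,\infty)$. Then
$\xi=dd^c(q\circ F)$ is semipositive, and it vanishes near the support of $\tau$.
The form $dd^c\log F$ is the sum of $h$ and the pullback of a Fubini--Study form
by $(\sigma_a)$. So $\xi$ is strictly positive on the open set
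\[G=\{(y,z)\in W:\ y\in U_t\setminus B_t,\ F(y,z)>m\}.\]
Finally, put
\[\Pi=-dd^c\log v=\frac{dv\wedge d^cv}{v^2}-\frac{\omega+h}{v}\]
and
\[\eta_x=h+x\lambda+\eps_1\Pi+R\,\xi,\qquad 1\le x\le T .\]

Assume that $t\ge8T\sup|\mu|$ and $0<\eps_1\le1/8$. Then (\ref{lambda}) gives
\begin{equation}\label{lower}
\eta_x\ \ge\ \tfrac12(h+x\theta^\sharp)+\eps_1\frac{dv\wedge d^cv}{v^2}.
\end{equation}
In particular
\[h\le2\eta_x,\qquad x\omega\le4\eta_x,\qquad
-\eta_x\le x\lambda\le3\eta_x .\]
The function $\log v$ is Lipschitz for $\eta_x$ and tends to infinity along $D$.
Hence $\eta_x$ is a complete K\"ahler form on $W$.

Let $N$ be the part of the support of $\tau$ on which $|s|^{1/t}\le1/2$. The next
lemma says that the twist costs very little.

\begin{lemma}
If $t$ is large and $\eps_1$ is small enough in terms of $t$, then for all
$x\in[1,T]$ and all $R\ge0$,
\[|\tau|_{\eta_x}\le C_T\ \hbox{ on }W,\qquad {\rm vol}_{\eta_x}(N)\le C_T/t .\]
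\end{lemma}
{\bf Proof.} Where $|s|^{1/t}\ge1/4$ we have $\tau=\delta$, and the first bound
is clear. On the rest of the support of $\tau$, the map $\Phi$ takes values in a
fixed compact set on which $\theta$ is K\"ahler. In a normal frame (\ref{lower})
gives $\Phi^*\theta\le2\eta_x$. So the forms $\tau_k^\sharp$ are uniformly
bounded. The same holds for $d\alpha$, and this proves the first bound.

Cover $D\cap(K\times\PP^n)$ by finitely many relatively compact charts with
holomorphic coordinates $(y,\zeta,z')$, where $y\in O\subset Y$ and
$z'\in O'\subset\C^{n-1}$. For large $t$ they cover $N$, and on $N$ we have
$|\zeta|^{1/t}\le2/3$. Consider the map
\[p_t:\pi^{-1}\big(O\times\{|w|\le2/3\}\big)\times O'\longrightarrow
Y\times\PP^n,\qquad (u,z')\longmapsto\big(y(u),\,w(u)^t,\,z'\big).\]
Its source is a relatively compact subset of $\cY\times\C^{n-1}$ which does not
depend on $t$. It covers the part of $N$ in the chart exactly $t$ times.

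Since $|w|\le2/3$, the derivative of $p_t$ is bounded independently of $t$. For
the branch $\zeta^{1/t}=w$, the composition $\Phi\circ p_t$ is
\[(u,z')\longmapsto\exp(-\varphi\circ p_t/2t)\cdot u,\]
where the dot denotes the $\C^*$-action on $\cY$. This map is smooth, and its
derivative is also bounded independently of $t$. By (\ref{lambda}), the forms
$p_t^*(h+x\lambda)$ are bounded by $C_T$. So the volume of $N$ for the metric
$h+x\lambda$ is at most $C_T/t$.

On $N$ we have $\xi=0$, and therefore
$\eta_x\le h+x\lambda+\eps_1v^{-2}dv\wedge d^cv$. The last term has rank one. It
increases the volume by at most
\[3n\,\eps_1\int_N(h+x\lambda)^{3n-1}\wedge v^{-2}dv\wedge d^cv .\]
For fixed $t$ this integral is finite, uniformly in $x$. Indeed $p_t^*v$ is
$-t\log|w|^2$ plus a smooth function, and $-\log(-\log|w|^2)$ is plurisubharmonic
on $\{|w|<1\}\subset\cY$, so that its $dd^c$ has locally finite mass. It remains
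to take $\eps_1$ small. \hfill$\Box$

\subsection{Proof of Theorem 4.1}

The support of $\tau$ minus $N$ is relatively compact in $W$. On this set
\[\tau=\delta,\qquad \xi=0,\qquad \lambda=\omega-c_0t^{-1}(\omega+h).\]
After decreasing $\eps_1$, we may assume that both $\eta_x-(h+x\omega)$ and
$x\lambda-x\omega$ have pointwise norm at most $C_T/t$ there.

The form $\delta$ has middle degree on $Y$. So its $L^2$ norm on $Y\times\PP^n$
for the product metric $h+x\omega$ does not depend on $x$. Together with
Lemma 4.1, this shows that for large $t$
\begin{equation}\label{bound}
\Big(\int_W|\tau|^2_{\eta_x}\,d{\rm vol}_{\eta_x}\Big)^{1/2}\le C_0,
\end{equation}
where $C_0$ is independent of $T$ and of all the other parameters.

The forms $\nu\wedge\tau$ and $d\nu\wedge\tau$ are in $L^2$. So by (\ref{kappa})
the forms $\beta$ and $\kappa\wedge\tau$ define the same class in $H^{4n}$. We
now check the three conditions of Theorem 2.1.

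\medskip

{\it Condition} 1). The pointwise norm of $\kappa$ is bounded in terms of $n$.
So (\ref{bound}) bounds $\|\beta\|$. Outside $N$ the form $\kappa\wedge\tau$ has
type $(2n,2n)$. By Lemma 4.1 its components of other types have $L^2$ norm at
most $C_Tt^{-1/2}$. The same is then true of its harmonic projection.

\medskip

{\it Condition} 3). We have $(h+x\omega)^n-\kappa=x\omega\wedge Q_x$, where
\[Q_x=\sum_{j=1}^n\Big(\binom nj-(-x)^{-j}\Big)(x\omega)^{j-1}\wedge h^{n-j}.\]
Put $\gamma_x=Q_x\wedge\tau$. This form is closed, and its norm is bounded in
terms of $n$ and $C_0$. The class $\eta_x^n\tau-\beta-x\lambda\gamma_x$ is
represented by
\[\big(\eta_x^n-(h+x\omega)^n\big)\wedge\tau
-(x\lambda-x\omega)\wedge Q_x\wedge\tau .\]
This form has $L^2$ norm at most $C_T/t$ outside $N$, and at most $C_Tt^{-1/2}$
on $N$.

Thus 1) and 3) hold for suitable $t$ and $\eps_1$, which we now fix. They hold
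for every $R$, because $\xi$ vanishes on the support of $\tau$.

\medskip

{\it Condition} 2). The forms $\lambda-\omega$, $h+\omega$, $\Pi$ and $\xi$ are
exact on $W$, and $\beta$ has compact support. So in $H_c^{4n+2}(W)$ we have
\[x\lambda\beta=x\,\omega\beta,\qquad \eta_x\beta=(x-1)\,\omega\beta .\]
It suffices to show that $\|\omega\beta\|\to0$ as $R\to\infty$, uniformly in $x$.

Put $U'=U_t\cap{\rm int}\,K$, and let $W'$ be the part of $W$ over $U'$. The class
of $\delta$ has a representative with compact support in $U'$. Hence
$\omega\beta$ comes from
\[H_c^{4n+2}(W')\simeq H_{2n-2}(W')\simeq H_{2n-2}(U').\]
The set $B_t$ has real codimension at least $2n$. So the corresponding homology
class of $U'$ is carried by a map of a finite complex of dimension $2n-2$ into
$U'\setminus B_t$.

As a smooth bundle, $W'\to U'$ is a vector bundle of real rank $2n$. Its pullback
to the complex has a nowhere vanishing section. Over $U'\setminus B_t$ the
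function $F$ tends to infinity along the fibers, locally uniformly. A large
multiple of the section therefore takes its values in $G$.

By Poincar\'e duality on $G$, the class $\omega\beta$ is represented by a closed
form of degree $4n+2$ with compact support in $G$. This form does not depend on
$R$ or $x$. On its support $\eta_x/R$ converges to the K\"ahler form $\xi$. So the
square of its $L^2$ norm is
\[O\big(R^{3n-(4n+2)}\big)=O(R^{-n-2}),\]
and 2) holds for large $R$.

\medskip

Theorem 2.1 and (\ref{ZZ}) now give
\[(-1)^nZ\cdot Z\ \ge\ -C'\Big(\frac1{\log T}+\eps\Big)^{1/2},\]
with $C'$ independent of $T$ and $\eps$. Let $T\to\infty$ and $\eps\to0$.
\hfill$\Box$

\subsection{Proof of Theorem 1.2}

Suppose that {\bf A} fails. Take $L$, $B_t$ and $U_t$ from Lemma 3.1. The
irreducible components of $B_t$ are compact, so those which meet $|Z|$ have
dimension at most $r$. Shrink $U_t$ so that it avoids the other components.

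We may assume that the $A_i$ are very ample. Let $M'\subset M$ be the
intersection of very general members of $|A_1|,\ldots,|A_{r-c}|$, and let $Y'$ be
its preimage in $Y$. Then $Y'$ is smooth of dimension $2c$, and $Z'=Z\cdot Y'$ is
a compact $c$-cycle. Only countably many subvarieties of $M$ are involved, so
$\dim(B_t\cap U_t\cap Y')\le c$ for all $t$. The sections of Lemma 3.1,
restricted to $Y'$, give condition b) of Theorem 4.1 with $n=c$.

Give $L$ a metric of positive curvature on $M$. Its curvature pulls back to a
complete K\"ahler form on $Y'$, and $c+1$ general sections of $L$ on $M$ give
condition a). Theorem 4.1 yields
\[(-1)^cZ\cdot Z\cdot A_1\cdots A_{r-c}=(-1)^cZ'\cdot Z'\ge0 .\]
\hfill$\Box$

\section{A weak Lefschetz theorem}

\begin{theo}
Let $M$ be a smooth projective variety of dimension $r+c$, where $1\le c\le r$.
Let $Z$ be an $r$-cycle in $M$ with connected support, and let $\Lambda$ be the
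image of $\pi_1(|Z|)$ in $\pi_1(M)$. Suppose that
$(-1)^cZ\cdot Z\cdot A^{r-c}<0$ for some ample $A$. Then there is an irreducible
subvariety $V\subset M$ such that:
\begin{enumerate}
\item[1)] $\dim V>r$ and $V$ meets $|Z|$;
\item[2)] the image of $\pi_1(V^{\rm norm})$ in $\pi_1(M)$ has a subgroup of
finite index which is conjugate into $\Lambda$.
\end{enumerate}
\end{theo}
{\bf Proof.} Let $Y\to M$ be the covering with fundamental group $\Lambda$. A
neighborhood of $|Z|$ which deformation retracts onto $|Z|$ lifts isomorphically
to $Y$. So $Z$ lifts to a compact cycle with the same intersection number. By
Theorem 1.2 this lift meets a compact irreducible $V'\subset Y$ of dimension
greater than $r$.

Let $V$ be the image of $V'$ in $M$. The normalization of $V'$ is a compact
connected component of $V^{\rm norm}\times_MY$. It is therefore a finite
unramified covering of $V^{\rm norm}$, and its fundamental group maps into a
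conjugate of $\Lambda$. \hfill$\Box$

\medskip

For $c=1$ we must have $V=M$, and we recover the familiar conclusion that
$\Lambda$ has finite index. For aspherical $M$ the conclusion can be expressed
through $\Lambda$ alone.

\begin{corr}
Let $M$, $Z$ and $\Lambda$ be as above, with no assumption on the sign. Suppose
that $M$ is aspherical and that $H_{2r+2}(\Lambda,\R)=0$. Then
$(-1)^cZ\cdot Z\cdot A^{r-c}\ge0$ for every ample $A$. In particular, if $Z$ is
an aspherical $\pi_1$-injective submanifold, then its conormal bundle satisfies
\[c_c(N^*_{Z/M})\cdot A^{r-c}\ge0 .\]
\end{corr}
{\bf Proof.} The covering $Y$ is a $K(\Lambda,1)$. A compact subvariety of $Y$ of
dimension greater than $r$ would show that $A^{r+1}$ is nonzero in
$H^{2r+2}(Y,\R)$. So case {\bf A} of Theorem 1.2 cannot occur. In the last
statement $Z$ is itself a $K(\Lambda,1)$, of real dimension $2r$. \hfill$\Box$

\section{Families of varieties with large fundamental group}

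\begin{theo}
Let $f:X\to B$ be a smooth morphism of smooth projective varieties. Suppose that
its fibers are connected of dimension $m\ge1$ and have large fundamental group.
Put $e=c_m(\Omega^1_{X/B})$. Then for every projective variety $V$ of dimension
$jm$ and all morphisms $g_1,\ldots,g_j:V\to X$,
\[\int_V g_1^*e\cdots g_j^*e\ \ge\ 0 .\]
\end{theo}
{\bf Proof.} After resolving singularities we may assume that $V$ is smooth. Let
$X_i\to V$ be the pullback of $f$ by $f\circ g_i$, and put
\[M=X_1\times_V\cdots\times_VX_j .\]
This is a smooth projective variety of dimension $2jm$. The maps $g_i$ define a
section $Z$ of $M\to V$, with normal bundle $\bigoplus g_i^*T_{X/B}$. Hence
\[(-1)^{jm}Z\cdot Z=\int_Vg_1^*e\cdots g_j^*e .\]

Because of the section, $\pi_1(M)$ is the semidirect product of $\pi_1(Z)$ and
the fundamental group of a fiber. Let $Y\to M$ be the covering with fundamental
group $\pi_1(Z)$. The fibers of $Y\to V$ are the universal coverings of the
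fibers of $M\to V$. They are products of universal coverings of fibers of $f$, so
they contain no compact analytic subset of positive dimension. Every compact
analytic subset of $Y$ is thus finite over $V$, and has dimension at most $jm$.
Now apply Theorem 1.2 to the lift of $Z$. \hfill$\Box$

\begin{corr}
In the same situation put $\kappa_j=f_*(e^{j+1})\in H^{2jm}(B)$. Then every
monomial $\kappa_{j_1}\cdots\kappa_{j_k}$ has nonnegative degree on every
subvariety $S\subset B$ of dimension $(j_1+\cdots+j_k)m$.
\end{corr}
{\bf Proof.} Let $V$ be the $k$-fold fiber product of $f^{-1}(S)$ over $S$. Apply
Theorem 6.1 to the projections $V\to X$, taking the $i$-th projection $j_i+1$
times. \hfill$\Box$

\section{Final remarks}

In case {\bf A} of Theorem 1.2 one cannot require the larger subvariety to
contain $Z$. Let $S$ be an abelian surface, and let $M$ be the blow up of
$\PP^2\times S$ at a point of $\PP^2\times\{0\}$. The strict transform $Z$ of
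$\PP^2\times\{0\}$ is simply connected. Its normal bundle is
$\cO(-E)^{\oplus2}$, where $E$ is the exceptional curve of $Z$, so $Z\cdot Z=-1$.
In the universal covering of $M$ the only compact irreducible threefolds are the
exceptional divisors. One of them meets a given lift of $Z$, and none contains
it.

Two questions are not settled here. The proof depends on a positive line bundle,
and we do not know whether Theorem 1.2 holds for coverings of arbitrary compact
K\"ahler manifolds. Also, the inequality is obtained as a limit, and the argument
gives no description of the cycles for which equality holds.

\end{document}
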